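\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,mathtools,enumitem}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\zo}{\{0,1\}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\define}{\coloneqq}
\DeclareMathOperator{\Exp}{\mathbb{E}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\gen}{gen}
\DeclareMathOperator{\nxt}{next}
\DeclareMathOperator{\Dec}{Dec}

\title{Pseudodeterministic Construction of Primes\\ on Every Input Length}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We give a randomized algorithm that, for every $n\ge2$, outputs one fixed $n$-bit prime with high probability in time $2^{\tilde O(n^{6/7})}$. More generally, the algorithm finds a canonical satisfying assignment of any polynomial-size circuit that accepts a noticeable fraction of its inputs. Earlier pseudodeterministic constructions of primes either took time $2^{\Omega(n)}$ or succeeded only for infinitely many $n$. The proof combines hardness--randomness tradeoffs with the non-rigidity of polynomial interpolation in characteristic two.
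\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Two people who cannot communicate, and who share no random bits, each want to write down an $n$-bit prime. This is easy: each of them tests random numbers until one is prime. The task changes if they must write down the \emph{same} prime. Both could look for the smallest $n$-bit prime, but nobody can prove that this search ends quickly. What they need is a \emph{pseudodeterministic} algorithm: a randomized algorithm that, with high probability, returns one canonical answer. The main question of the paper that introduced this notion~\cite{GG11} was:
\begin{center}
\emph{How quickly can a canonical $n$-bit prime be constructed?}
\end{center}
If the algorithm has to work for every $n$, the best published bound we know is the deterministic time $2^{n/2+o(n)}$ of Lagarias and Odlyzko~\cite{LO87}. Far better bounds hold for \emph{infinitely many} $n$. Oliveira and Santhanam~\cite{OS17} achieved time $2^{n^\varepsilon}$ for each $\varepsilon>0$, and Chen, Lu, Oliveira, Ren, and Santhanam~\cite{CLORS23} achieved polynomial time. The latter paper points out that even subexponential time is open if all input lengths are required.

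We give the first construction that works on all lengths and runs in time $2^{o(n)}$.

\begin{theorem}\label{thm:primes}
There are a randomized algorithm and a sequence of primes $p_n\in[2^{n-1},2^n)$ such that, for every $n\ge2$, the algorithm on input $1^n$ runs in time $2^{O(n^{6/7}\log^{3/2}n)}$ and outputs $p_n$ with probability at least $1-2^{-n}$.
\end{theorem}

The proof uses only that primes are plentiful and easy to recognize. It is a special case of a worst-case algorithm for circuits.

\begin{theorem}\label{thm:main}
There is a randomized algorithm with the following guarantee. Let $T$ be a boolean circuit with $n$ inputs and size at most $2^{n^{1/4}}$ that accepts at least a $2^{-n^{1/4}}$ fraction of $\zo^n$. Then there is a string $x_T$ with $T(x_T)=1$ such that the algorithm, given $T$, runs in time $2^{O(n^{6/7}\log^{3/2}n)}$ and outputs $x_T$ with probability at least $1-2^{-n}$.
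\end{theorem}

In particular, every property in $\mathsf P$ of inverse-polynomial density has such a construction on every length. Theorem~\ref{thm:main} also applies to search problems with arbitrary inputs.

\begin{corollary}\label{cor:search}
Consider a search problem whose solutions can be verified in deterministic polynomial time. Suppose a polynomial-time algorithm solves every instance of length $N$ with probability at least $1/\mathrm{poly}(N)$, using $m\ge\log^5N$ random bits. Then the problem has a pseudodeterministic algorithm that runs in time $2^{\tilde O(m^{6/7})}$ on every instance.
\end{corollary}

No black-box argument can prove these results. Goldwasser, Impagliazzo, Pitassi, and Santhanam~\cite{GIPS21} showed that a pseudodeterministic algorithm with only oracle access to $T$ needs $\Omega(2^{n/2})$ queries, even when $T$ accepts half of its inputs. Our algorithm uses the individual gates of $T$, and $x_T$ may depend on the circuit as well as on the function it computes.

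\subsection{Our techniques}

Like~\cite{CLORS23}, we build on the framework of Chen and Tell~\cite{CT21}. A long computation is written as a sequence of low-degree polynomials, as in~\cite{She92,GKR15}, and each polynomial is used to generate candidate solutions. If all of its candidates fail, the polynomial can be learned, and this speeds up the computation~\cite{IW01,TV07}. Our learner combines the Nisan--Wigderson generator~\cite{NW94}, list decoding as in~\cite{STV01}, and the use of axis-parallel lines by Miltersen and Vinodchandran~\cite{MV05}.

Earlier constructions play one input length against another, and so they cannot choose the length on which they succeed. We work with a single circuit. We build sets of candidates that are \emph{closed}: each contains all the candidates generated by the polynomials used to check it. For a closed set, a failure to learn answers the very question we were asking, namely whether the set contains a solution.

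To obtain closed sets, we need the polynomials that check a set of candidates to be smaller than that set, although they describe the entire computation of $T$ on it. This is where non-rigidity enters. Dvir and Edelman~\cite{DE19}, following Alman and Williams~\cite{AW17} and using the Croot--Lev--Pach lemma~\cite{CLP17}, showed that every convolution matrix over $\F_2^b$ is the sum of a sparse matrix and a low-rank matrix. Interpolation from an additive subgroup consists of such convolutions. We recompute the sparse part whenever it is needed, and learn only the low-rank part. Related uses of non-rigidity appear in work on data structures~\cite{DGW19} and on Kronecker products~\cite{Alm21}. Section~\ref{sec:overview} gives an overview.

\subsection{History and Motivations}

Gat and Goldwasser~\cite{GG11} proposed pseudodeterminism as a way to get reproducible answers from randomized algorithms. Constructing primes is the standard test case, and the deterministic version of that problem was the subject of the fourth Polymath project~\cite{TCH12}. Pseudodeterministic constructions are also connected to hierarchy theorems and to time-bounded Kolmogorov complexity~\cite{LOS21}. For example, Theorem~\ref{thm:primes} shows that every length $n$ has a prime with an $O(\log n)$-bit description that can be decoded in randomized time $2^{\tilde O(n^{6/7})}$. An infinitely-often restriction has been removed before in a different setting: Li~\cite{Li24} did so for the single-valued constructions of hard truth tables in symmetric time due to~\cite{CHR24}.

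Our starting point was the work of G\"o\"os, Harms, Riazanov, Sofronova, Sokolov, and Yuan~\cite{GHRSSY26}, who separate randomized from pseudodeterministic communication exponentially. Watson~\cite{Wat26} has since strengthened their randomized upper bound to zero-sided error. In both separations the hard problem is a partial function, whose valid outputs cannot be recognized efficiently. G\"o\"os et al.\ ask what happens for total search problems with efficiently checkable solutions. We study that question for ordinary algorithms, where pseudodeterminism originated. Corollary~\ref{cor:search} shows that, for such problems, a canonical solution can always be found much faster than by trying all random strings.

\subsection{Open Problems}

\paragraph*{Faster algorithms.}
Our exponent is a fixed constant below $1$. We do not reach polynomial time, nor the time bound of~\cite{OS17}.
\begin{conjecture}
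For every $\varepsilon>0$, a canonical $n$-bit prime can be constructed for all $n$ in time $2^{O(n^\varepsilon)}$.
\end{conjecture}
The exponent $6/7$ balances the seed length of the generator against the non-rigidity bound, and it is probably not optimal. Going below $1/2$ seems to require a replacement for the tensor-product codes used here.

\paragraph*{Randomized verifiers.}
We need a deterministic circuit for recognizing solutions. For a dense property in $\mathsf{BPP}$ one can sample a correct circuit, but different samples lead to different canonical answers. Does Theorem~\ref{thm:main} extend to such properties?

\paragraph*{Zero error.}
With small probability our algorithm returns a non-canonical solution. Can it be made to report failure instead?

\section{Warm-Up and Proof Overview}\label{sec:overview}

This section is informal and is not used in the proofs. Call $x$ a \emph{solution} if $T(x)=1$, and assume that at least half of all strings are solutions.

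\subsection{Warm-Up: A Win--Win Argument and Its Gray Zone}

Think of a low-degree polynomial $P$ as a huge table. A hardness--randomness construction assigns to $P$ a set $\gen(P)$ of candidates. If none of them is a solution, then $P$ can be \emph{learned}: after a few queries to $P$, we can evaluate it everywhere using only $T$.

Suppose we want to know whether a huge set $W$ contains a solution. Arithmetizing the computation of $T$ on all of $W$ gives tables $P_1,\dots,P_m$. Each entry of a table is determined by a few entries of earlier tables, and the last table reveals the answer. If we evaluate the last table recursively, the costs of the steps multiply. If we learn each table before moving to the next, the costs only add. With $W'\define\bigcup_i\gen(P_i)$, there are two outcomes:
\begin{itemize}[noitemsep]
\item Learning succeeds, and we find out exactly whether $W$ contains a solution.
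\item Learning fails, and we find out that $W'$ contains a solution.
\end{itemize}
When $W'$ contains a moderate number of solutions, the outcome may depend on our random bits. The two outcomes then send the search in different directions, and we lose pseudodeterminism.

This gray zone would be harmless if $W'\subseteq W$, since both outcomes would then tell us whether $W$ contains a solution. We might try to enlarge $W$ to $W\cup W'\cup W''\cup\cdots$. The process stops if each set is much smaller than the previous one. However, a table that records even one gate of $T$ on every candidate already has $|W|$ entries, and $W'$ comes out larger than $W$.

\subsection{Proof Overview}

We measure a table by its number of variables. The proof has three parts.

\paragraph{Learning Lemma.}
We use a generator whose seed consists of an axis-parallel line of $P$ and a short additional string. Thus $\gen(P)$ can be indexed by a grid with only a few more variables than $P$.

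\paragraph{Checking Lemma.}
For a gate of $T$, let $f$ list the values of that gate on all candidates in $\gen(P)$. Individual values of $f$ are cheap, since we can run $T$ on one candidate. What we need is the low-degree extension $\hat f$. By non-rigidity, a value of $\hat f$ is a combination of a few values of $f$ and a few entries of some \emph{smaller} tables. These smaller tables can in turn be computed, one variable at a time, from the extensions of the preceding gates. So $\gen(P)$ can be checked with tables that have one variable fewer than $P$. We call them the \emph{successors} of $P$.

\paragraph{Decision and search.}
Call $P$ \emph{live} if $P$ or one of its iterated successors generates a solution. The candidates involved form a closed set, so liveness can be decided with bounded error and no gray zone. We then walk from a trivially live table to smaller and smaller live tables, until brute force applies.

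\section{Proof of the Main Theorem}\label{sec:main}

We prove the following form of Theorem~\ref{thm:main}. Appendix~\ref{sec:appendix} derives the statements of the introduction from it.

\begin{theorem}\label{thm:detailed}
The conclusion of Theorem~\ref{thm:main} holds for circuits $T$ of size at most $2^{n^{2/7}}$ that accept at least half of $\zo^n$.
\end{theorem}

Fix such a circuit $T$. We assume that $n$ is sufficiently large, since small $n$ can be handled by brute force. Logarithms are to base $2$. Set
\[
\lambda\define\lceil n^{3/7}\rceil,\quad
\rho\define\lceil\log(1024n^4)\rceil,\quad
\ell\define\lambda+\rho,\quad
h\define2^\lambda,\quad
q\define2^\ell,\quad
d_0\define\lceil n/\ell\rceil+1 .
\]
Thus $d_0=O(n^{4/7})$ and $q\ge1024n^4h$. Let $K\define\F_q$, and let $\Tr\colon K\to\F_2$ be the trace. All bases, orderings, and similar choices are made by fixed deterministic rules.

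Put $\tau\define2^{n^{6/7}\log^{3/2}n}$. An algorithm is \emph{efficient} if it runs in time $\tau^{O(1)}$, with an absolute constant in the exponent. Every algorithm has access to $T$. An oracle call counts as one step, and we account separately for the cost of answering it.

\begin{definition}[Tables]
A \emph{table} is a polynomial $P\in K[y_1,\dots,y_d]$, where $1\le d\le d_0$, of degree less than $2h$ in each variable. A \emph{line} of $P$ is a univariate polynomial obtained by fixing all variables but one to elements of $K$.
\end{definition}

A \emph{probe} is a sequence $\pi=((x_1,z_1),\dots,(x_n,z_n))$ of pairs in $K^2$. It maps a univariate polynomial $p$ to the string
\[
\pi(p)\define\big(\Tr(z_1p(x_1)),\dots,\Tr(z_np(x_n))\big)\in\zo^n .
\]
One probe plays a special role. Fix distinct $\alpha_1,\dots,\alpha_{d_0-1}\in K$ and an $\F_2$-basis $\theta_1,\dots,\theta_\ell$ of $K$. Let $\pi_*$ consist of the first $n$ of the pairs $(\alpha_i,\theta_j)$. In Section~\ref{sec:learning} we define an efficiently computable set $\Pi$ of $2^{O(n^{4/7})}$ probes that contains $\pi_*$.

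\begin{definition}[Candidates]
For a table $P$, let $\gen(P)\define\{\pi(p): p\text{ is a line of }P,\ \pi\in\Pi\}$.
\end{definition}

The two main ingredients are proved in Sections~\ref{sec:learning} and~\ref{sec:checking}.

\begin{lemma}[Learning Lemma]\label{lem:learning}
There is an efficient randomized algorithm that, given oracle access to a table $P$, outputs a string called a \emph{sketch}. There is also an efficient deterministic evaluator that, given a sketch and a point $y\in K^d$, returns an element of $K$ or $\bot$, without access to $P$. With probability at least $1-2^{-3n}$ the sketch is \emph{good}, meaning that:
\begin{enumerate}[noitemsep]
\item for every $y$, the evaluator returns $P(y)$ or $\bot$; and
\item if $\gen(P)$ contains no solution, the evaluator never returns $\bot$.
\end{enumerate}
\end{lemma}

\begin{lemma}[Checking Lemma]\label{lem:checking}
To every table $P$ in $d$ variables we can associate tables $P_1,\dots,P_m$ in $d-1$ variables, called its \emph{successors}, and a polynomial $\Phi_P$ over $K$ of total degree at most $q/2$. They are determined by $T$ and $P$. Here $m\le2^{O(n^{2/7})}$, and $m=0$ if $d=1$. Moreover:
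\begin{enumerate}[noitemsep]
\item $P_i$ can be evaluated efficiently with oracle access to $P,P_1,\dots,P_{i-1}$;
\item $\Phi_P$ can be evaluated efficiently with oracle access to $P,P_1,\dots,P_m$; and
\item $\Phi_P\neq0$ if and only if $\gen(P)$ contains a solution.
\end{enumerate}
The evaluation algorithms are deterministic. They, and the number $m$, are computed efficiently from $T$ and $d$.
\end{lemma}

\begin{definition}[Live Tables]
A table $P$ is \emph{live} if $\gen(P)$ contains a solution or some successor of $P$ is live.
\end{definition}

This recursion is well founded because successors have fewer variables. Whether $P$ is live depends only on $T$ and $P$.

\begin{lemma}[Decision Lemma]\label{lem:decision}
There is an efficient randomized algorithm that, given oracle access to any table $P$, decides whether $P$ is live with error probability at most $2^{-2n}$.
\end{lemma}

We prove this in Section~\ref{sec:decision}. First we show how the lemmas give the theorem.

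\begin{proof}[Proof of Theorem~\ref{thm:detailed} given Lemmas~\ref{lem:learning}, \ref{lem:checking}, and~\ref{lem:decision}]
We begin by defining $x_T$. Consider the table in $d_0$ variables
\[
P^{\mathrm{init}}(x,y_1,\dots,y_{d_0-1})\define\sum_{i=1}^{d_0-1}y_i\,x^{i-1}.
\]
Its lines in the direction of $x$ are all the polynomials of degree less than $d_0-1$. These take arbitrary values at $\alpha_1,\dots,\alpha_{d_0-1}$, and $v\mapsto(\Tr(\theta_jv))_{j\in[\ell]}$ is a bijection from $K$ to $\zo^\ell$. Using $\pi_*$ we get $\gen(P^{\mathrm{init}})=\zo^n$, so $P^{\mathrm{init}}$ is live.

Let $P$ be a live table in $d\ge2$ variables. Form a list of tables in $d-1$ variables. The list starts with the $2q$ \emph{restrictions} obtained by fixing the first or the second variable of $P$ to an element of $K$. It continues with the successors $P_1,\dots,P_m$. Every line of $P$ fixes at least one of the first two variables, so it is a line of some restriction. Therefore
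\begin{equation}\label{eq:restrictions}
\text{if no restriction is live, then $\gen(P)$ contains no solution.}
\end{equation}
In that case some successor is live, because $P$ is. So the list always contains a live table, and we let $\nxt(P)$ be the first one.

Applying $\nxt$ to $P^{\mathrm{init}}$ a total of $d_0-1$ times gives a live univariate table $P^{\mathrm{fin}}$. It has no successors, so $\gen(P^{\mathrm{fin}})$ contains a solution. Let $x_T$ be the lexicographically first one.

The algorithm follows this sequence of tables, and keeps a procedure for evaluating the current table $P$. One stage goes as follows.
\begin{enumerate}
\item Apply the Decision Lemma to the restrictions in order. If one is live, move to the first such restriction and end the stage.
\item Otherwise, learn a sketch of $P$. By~\eqref{eq:restrictions}, a good sketch evaluates $P$ correctly everywhere.
\item For $i=1,\dots,m$, evaluate $P_i$ through the Checking Lemma, answering its oracle calls from the sketches of $P,P_1,\dots,P_{i-1}$. Apply the Decision Lemma to $P_i$. If $P_i$ is live, move to it and end the stage. If not, learn a sketch of $P_i$. Since $\gen(P_i)$ then contains no solution, a good sketch evaluates $P_i$ correctly everywhere.
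\end{enumerate}
After the last stage, enumerate $\gen(P^{\mathrm{fin}})$, which has at most $|\Pi|$ elements, and output its first solution. If anything unexpected happens, such as a sketch returning $\bot$ in these evaluations, abort.

There are $\tau^{O(1)}$ calls to the Learning and Decision Lemmas, each with fresh randomness. As long as the earlier calls have succeeded, the next call receives a correct oracle. Hence all calls succeed with probability at least $1-\tau^{O(1)}2^{-2n}\ge1-2^{-n}$, and then the output is $x_T$.

It remains to see that the cost of evaluating the current table does not compound from stage to stage. The evaluation procedure always has the same form. It substitutes constants for some variables, and then runs either the formula for $P^{\mathrm{init}}$ or \emph{one} algorithm of the Checking Lemma whose oracle calls are answered from sketches. Evaluating a sketch makes no oracle calls. So the procedure is efficient, with the same exponent in every stage, and the total time is $\tau^{O(1)}$.
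\end{proof}

\subsection{Proving the Decision Lemma}\label{sec:decision}

Consider the tree with root $P$ in which the children of a table are its successors. It has depth less than $d_0$, and so it has $2^{O(n^{2/7}d_0)}=2^{O(n^{6/7})}$ nodes. The table $P$ is live if and only if $\gen(Q)$ contains a solution for some node $Q$.

We run the following procedure on the root. It receives a way to evaluate a table $Q$, and returns a sketch of $Q$.

\medskip\noindent$\textsc{Visit}(Q)$:
\begin{enumerate}[noitemsep]
\item Learn a sketch of $Q$.
\item For each successor $Q_i$ in order, call $\textsc{Visit}(Q_i)$ and keep the sketch it returns. To evaluate $Q_i$, use the Checking Lemma and the sketches of $Q,Q_1,\dots,Q_{i-1}$.
\item Use the sketches to evaluate $\Phi_Q$ at $3n$ independent uniform points. If some value is nonzero, stop the whole algorithm and answer ``live''.
\item Return the sketch of $Q$.
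\end{enumerate}
If a sketch ever returns $\bot$, we stop and answer ``live''. If the call at the root returns, we answer ``not live''.

Each node takes time $\tau^{O(1)}$, because a query made by its learner is answered either by the oracle for $P$ or by one algorithm of the Checking Lemma running on sketches. So the algorithm is efficient.

For correctness, draw the random bits for all nodes in advance. Say that a node $Q$ is \emph{unlucky} in either of two cases: its learner, run with a correct oracle, would output a sketch that is not good; or $\Phi_Q\ne0$ and all $3n$ test points are roots. By the Learning Lemma and the Schwartz--Zippel lemma, this has probability at most $2\cdot2^{-3n}$. So with probability at least $1-2^{-2n}$ no node is unlucky. Assume this.

By induction over the execution, every value computed before the algorithm stops is correct, and every completed sketch is good. If the sketch of a node $Q$ returns $\bot$, then $\gen(Q)$ contains a solution. The same holds if a nonzero value of $\Phi_Q$ is found. In both cases $P$ is live. If instead the root call returns, then step 3 was completed at every node $Q$, so every $\Phi_Q$ is zero and $P$ is not live. \qed

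\section{Learning a Table}\label{sec:learning}

\subsection{The Probes}

We use a Nisan--Wigderson design~\cite{NW94}. Let $w$ be the least power of two with $w\ge n^{1/7}$. Fix a map $c\colon[2\ell]\to\F_w$ whose fibers have size at most $\lceil2\ell/w\rceil$. Since $w^7\ge n$, there are distinct polynomials $\varphi_1,\dots,\varphi_n\in\F_w[X]$ of degree at most $6$. In the universe $U\define[2\ell]\times\F_w$, put
\[
I_j\define\{(i,\varphi_j(c(i))):i\in[2\ell]\}.
\]
Then $|U|=O(n^{4/7})$ and $|I_j|=2\ell$. Two different sets $I_j$ share at most $a\define6\lceil2\ell/w\rceil=O(n^{2/7})$ elements.

For a seed $u\in\zo^U$, read the $2\ell$ bits $u|_{I_j}$ as a pair $(x_j,z_j)\in K^2$. This gives a probe $\pi_u$. Define
\[
\Pi\define\{\pi_u:u\in\zo^U\}\cup\{\pi_*\}.
\]

\subsection{Decoding One Line}

We need the following list-decoding algorithm. The first coordinates of the points need not be distinct.

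\begin{lemma}[Guruswami--Sudan \cite{GS99}]\label{lem:gs}
Given a set of $N$ points in $K^2$, a degree bound $\Delta\ge1$, and a number $t>\sqrt{\Delta N}$, one can list all polynomials of degree at most $\Delta$ whose graphs contain at least $t$ of the points, in deterministic time $\mathrm{poly}(N,q)$.
\end{lemma}

\begin{lemma}[Line Decoding]\label{lem:line}
One can efficiently sample a set $J\subseteq K$ of size $2^{O(n^{2/7})}$ together with an efficient deterministic procedure $\Dec$ on inputs in $K^J$, such that the following holds. For every $p\in K[X]$ of degree less than $2h$, with probability at least $1-2^{-5n}$:
\begin{enumerate}[noitemsep]
\item $\Dec(p|_J)\in\{p,\bot\}$; and
\item if no $\pi(p)$ with $\pi\in\Pi$ is a solution, then $\Dec(p|_J)=p$.
\end{enumerate}
\end{lemma}

\begin{proof}
A \emph{trial} consists of a uniform index $i\in[n]$, uniform values for the bits of a seed $u$ outside $I_i$, and uniform bits $\zeta_{i+1},\dots,\zeta_n$. Given $(x,z)\in K^2$, complete $u$ by writing $(x,z)$ on $I_i$. For $\beta\in\zo$ define
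\[
T_\beta(x,z)\define T\big(\pi_u(p)_1,\dots,\pi_u(p)_{i-1},\beta,\zeta_{i+1},\dots,\zeta_n\big),
\]
and let $\Gamma\define T_1-T_0$, a function with values in $\{-1,0,1\}$. For $j<i$, the $j$th pair of $\pi_u$ depends on at most $a$ bits of $(x,z)$. Hence all of $\Gamma$ can be computed from the values of $p$ at $n2^a$ or fewer points, and these points depend only on the trial.

Define
\[
\hat\Gamma(x,v)\define\Exp_{z\in K}\big[(-1)^{\Tr(zv)}\Gamma(x,z)\big],
\qquad
\mathcal P\define\{(x,v)\in K^2:\hat\Gamma(x,v)\ge1/(4n)\}.
\]
Parseval's identity gives $\sum_v\hat\Gamma(x,v)^2\le1$ for each $x$, so $|\mathcal P|\le16n^2q$. Since $q>512n^4h$, we have $q/(4n)>\sqrt{2h\cdot16n^2q}$. By Lemma~\ref{lem:gs}, we can list in time $\mathrm{poly}(q)$ all polynomials of degree less than $2h$ that pass through at least $q/(4n)$ points of $\mathcal P$. This is the \emph{list} of the trial.

Suppose that no $\pi_u(p)$ is a solution. We claim that the list contains $p$ with probability at least $1/(2n)$. Let $\eta_i$ be the probability that $T$ accepts the first $i$ bits of $\pi_u(p)$, for uniform $u$, followed by $n-i$ uniform bits. Then $\eta_0\ge1/2$ and $\eta_n=0$. For fixed $i$, write $\beta=\Tr(zp(x))$ for the $i$th bit of $\pi_u(p)$. Then
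\[
\eta_{i-1}-\eta_i=\Exp\Big[\frac{T_0+T_1}{2}-T_\beta\Big]=\frac12\Exp\big[(-1)^{\beta}\,\Gamma\big].
\]
Averaging over $i$ shows that $\Exp_x\hat\Gamma(x,p(x))$ has mean at least $1/n$ over the trial. This quantity is at most $1$, so it is at least $1/(2n)$ with probability at least $1/(2n)$. When that happens, $\hat\Gamma(x,p(x))\ge1/(4n)$ for at least $q/(4n)$ values of $x$, and $p$ is in the list. This proves the claim.

Now sample $12n^2$ independent trials and $7n$ independent uniform \emph{check points} in $K$. Let $J$ consist of the check points and all the points needed by the trials, so that $|J|\le12n^32^a+7n$. The procedure $\Dec$ computes all the lists. It outputs the first listed polynomial that agrees with its input at every check point, or $\bot$ if there is none.

The lists are independent of the check points and have total size $n^{O(1)}q^{O(1)}\le2^n$. A listed polynomial other than $p$ passes all checks with probability at most $(2h/q)^{7n}\le2^{-7n}$. So with probability at least $1-2^{-6n}$ no such polynomial passes. Under the hypothesis of item 2, the polynomial $p$ is missing from all lists with probability at most $(1-1/(2n))^{12n^2}\le2^{-6n}$. A union bound finishes the proof.
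\end{proof}

\subsection{From Lines to Tables}

\begin{proof}[Proof of the Learning Lemma]
Sample $(J,\Dec)$ as in Lemma~\ref{lem:line}. The sketch consists of this sample and the values of $P$ on $J^d$. The number of queries is at most $|J|^{d_0}=2^{O(n^{6/7})}$.

We describe how to evaluate $P$ on $K^i\times J^{d-i}$, by recursion on $i$. For $i=0$, look up the value. For $i\ge1$, consider the line in direction $i$ through the given point. Its values on $J$ are values of $P$ on $K^{i-1}\times J^{d-i+1}$, and we obtain them recursively. Apply $\Dec$ to these values and evaluate the resulting polynomial at the $i$th coordinate. If any call to $\Dec$ returns $\bot$, return $\bot$. The case $i=d$ is the evaluator. It makes at most $d|J|^d$ calls to $\Dec$, so it is efficient.

The table has at most $d_0q^{d_0-1}\le2^{2n}$ lines. With probability at least $1-2^{-3n}$, both conclusions of Lemma~\ref{lem:line} hold for all of them at once. Induction on $i$ then shows that the sketch is good.
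\end{proof}

\section{Completing the Checking Lemma}\label{sec:checking}

Write $K=H\oplus C$ as a direct sum of $\F_2$-subspaces, with $|H|=h$ and $|C|=2^\rho$. For $x\in H^D$, let $\chi_x$ be the polynomial of degree less than $h$ in each of $D$ variables that equals $1$ at $x$ and $0$ elsewhere on $H^D$. It is the product of the corresponding univariate polynomials. The \emph{extension} of $f\colon H^D\to K$ is
\[
\hat f\define\sum_{x\in H^D}f(x)\chi_x .
\]
It is the unique polynomial of degree less than $h$ in each variable that agrees with $f$ on $H^D$.

Let $k$ be the least integer with
\begin{equation}\label{eq:k}
h^k\ge d_0\cdot2^{\rho d_0}\cdot|\Pi| .
\end{equation}
Then $k=O(n^{1/7}\log n)$, and in particular $k<\lambda$. Indexing the candidates will cost $k$ extra variables, and non-rigidity will remove $k$ variables.

\subsection{Interpolation Is Not Rigid}

Let $E$ be the matrix with rows indexed by $y\in K^\lambda$, columns indexed by $x\in H^\lambda$, and entries $E(y,x)\define\chi_x(y)$. It maps a function on $H^\lambda$ to its extension. Set
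\[
b\define\lambda^2,\qquad
r\define\Big\lceil\sqrt{2b\,(k\lambda+\rho\lambda+1)}\Big\rceil=O\big(n^{5/7}\sqrt{\log n}\big),\qquad
\mu\define(b+1)^r .
\]
Note that $r<b$. The next proof is the argument of Dvir and Edelman~\cite{DE19}, applied to each coset of $H^\lambda$, with the parameters we need.

\begin{lemma}[Non-Rigidity]\label{lem:rigid}
One can efficiently and deterministically compute a decomposition $E=S+AB$ in which every row of $S$ has at most $\mu$ nonzero entries, and the columns of $A$ and the rows of $B$ are indexed by $H^{\lambda-k}$.
\end{lemma}

\begin{proof}
Since $H$ is an additive group of characteristic two, $\chi_x(y)=\chi_0(y+x)$. Fix $c\in C^\lambda$ and consider the rows $y=c+x'$ with $x'\in H^\lambda$. On these rows,
\[
E(c+x',x)=\phi(x'+x),\qquad\text{where }\phi(u)\define\chi_0(c+u).
\]
Identify $H^\lambda$ linearly with $\F_2^b$. Write $\phi$ as a multilinear polynomial over $K$ in the $b$ bits of its argument. Let $\phi_0$ be the sum of its terms of degree less than $b-r$, and let $\phi_1\define\phi-\phi_0$.

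Every monomial of $\phi_1$ has degree at least $b-r$, so $\phi_1$ vanishes at all points of Hamming weight less than $b-r$. Each row of the matrix $\phi_1(x'+x)$ therefore has at most $\sum_{i\le r}\binom bi\le\mu$ nonzero entries. These matrices, for all $c$, form $S$.

In characteristic two, addition of bits agrees with addition in $K$. So $\phi_0(x'+x)$ is a polynomial of total degree less than $b-r$ in the bits of $x'$ and $x$, and it is multilinear in them. Each of its monomials has degree at most $(b-r)/2$ in $x'$ or in $x$. Grouping the monomials by this low-degree part, as in~\cite{CLP17}, bounds the rank of the matrix $\phi_0(x'+x)$ by
\[
2\sum_{i\le(b-r)/2}\binom bi\le2^{b+1}\exp\Big(-\frac{r^2}{2b}\Big)\le2^{\,b-k\lambda-\rho\lambda}.
\]
The first inequality is Hoeffding's bound, and the second is the choice of $r$. There are $2^{\rho\lambda}$ choices of $c$, so $E-S$ has rank at most $2^{b-k\lambda}=h^{\lambda-k}$. Gaussian elimination gives $A$ and $B$, padded with zeros if necessary. Everything takes time $\mathrm{poly}(q^\lambda)=2^{O(n^{6/7})}$.
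\end{proof}

\subsection{Evaluating an Extension from Smaller Tables}

Let $D\le d_0+k$, and put $g\define\lfloor D/\lambda\rfloor=O(n^{1/7})$. Split a point with $D$ coordinates as $x=(x_1,\dots,x_g,x_*)$, where each $x_j$ is a block of $\lambda$ coordinates and $x_*$ holds the remaining ones, of which there are fewer than $\lambda$. The notation $x_{>j}$ includes $x_*$.

For $f\colon H^D\to K$ and $j\in[g]$, define the $j$th \emph{compression} $Y_j[f]$ to be the extension of the function
\begin{equation}\label{eq:compression}
(x_{<j},v,x_{>j})\longmapsto\sum_{x_j\in H^\lambda}B(v,x_j)\,f(x),\qquad v\in H^{\lambda-k}.
\end{equation}
It is a polynomial in $D-k$ variables.

\begin{lemma}[Local Extension]\label{lem:local}
Given oracle access to $f$ on $H^D$ and to $Y_1[f],\dots,Y_g[f]$ on $K^{D-k}$, one can efficiently and deterministically evaluate $\hat f$ at any point of $K^D$.
\end{lemma}

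\begin{proof}
Fix $y\in K^D$, and abbreviate $E_i=E(y_i,x_i)$ and $S_i=S(y_i,x_i)$. By definition,
\[
\hat f(y)=\sum_{x\in H^D}\Big(\prod_{i\le g}E_i\Big)\chi_{x_*}(y_*)f(x).
\]
Substitute the telescoping identity
\[
\prod_{i\le g}E_i=\prod_{i\le g}S_i+\sum_{j=1}^g\Big(\prod_{i<j}S_i\Big)(E_j-S_j)\Big(\prod_{j<i\le g}E_i\Big),
\]
together with $E_j-S_j=\sum_vA(y_j,v)B(v,x_j)$. In the $j$th term, the sum over $x_j$ and $x_{>j}$ is exactly a value of $Y_j[f]$. We obtain
\begin{align*}
\hat f(y)={}&\sum_{x\in H^D}\Big(\prod_{i\le g}S_i\Big)\chi_{x_*}(y_*)\,f(x)\\
&+\sum_{j=1}^g\ \sum_{x_{<j}}\ \sum_{v\in H^{\lambda-k}}\Big(\prod_{i<j}S_i\Big)A(y_j,v)\;Y_j[f](x_{<j},v,y_{>j}).
\end{align*}
For each $i$, at most $\mu$ choices of $x_i$ give $S_i\neq0$, and we can list them. Hence we need to sum at most
\[
(g+1)\,\mu^g\,h^\lambda=2^{O(gr\log n+\lambda^2)}=\tau^{O(1)}
\]
terms. This includes the case $g=0$, where only the first sum is present.
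\end{proof}

\subsection{Constructing the Successors}

We now prove the Checking Lemma. Let $P$ be a table in $d$ variables, and set $D\define d-1+k$.

\subsubsection{Indexing the Candidates}

A \emph{label} is a triple $(i,c,\pi)\in[d]\times C^{d-1}\times\Pi$. By~\eqref{eq:k} there are at most $h^k$ labels. Fix an efficiently computable map from $H^k$ onto the set of labels.

Suppose $\beta\in H^k$ has label $(i,c,\pi)$, and let $(x_j,z_j)$ be the $j$th pair of $\pi$. For $y\in K^{d-1}$, let $R_{\beta,j}(y)$ be $z_j$ times the value of $P$ at the point whose $i$th coordinate is $x_j$ and whose other coordinates are $y+c$. For $j\in[n]$, define a polynomial in $D$ variables by
\[
Q_j(y,y')\define\sum_{\beta\in H^k}\chi_\beta(y')\,R_{\beta,j}(y).
\]
It has degree less than $2h$ in each variable, and it can be evaluated anywhere with $h^k=\tau^{O(1)}$ queries to $P$.

At a point $\xi=(y,\beta)\in H^D$, the string $(\Tr Q_1(\xi),\dots,\Tr Q_n(\xi))$ equals $\pi(p)$, where $p$ is the line of $P$ in direction $i$ whose other coordinates are $y+c$. Since $K=H\oplus C$, every line and every probe arise in this way. Thus
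\begin{equation}\label{eq:index}
\gen(P)=\big\{(\Tr Q_1(\xi),\dots,\Tr Q_n(\xi)):\xi\in H^D\big\}.
\end{equation}

\subsubsection{Running the Circuit on All Candidates}

Convert $T$ into an arithmetic circuit $\Psi$ over $K$ that computes
\[
\Psi(v_1,\dots,v_n)=T(\Tr v_1,\dots,\Tr v_n)\qquad\text{for all }v\in K^n .
\]
We use the constant $1$ and gates $+,\times$ of fan-in two. Each trace $v+v^2+\dots+v^{2^{\ell-1}}$ takes $O(\ell)$ gates, and each boolean gate takes $O(1)$ gates. So $\Psi$ has $2^{O(n^{2/7})}$ gates. Order them topologically.

For a gate $\gamma$ and $\xi\in H^D$, let $f_\gamma(\xi)$ be the value of $\gamma$ on the input $(Q_1(\xi),\dots,Q_n(\xi))$. We can compute $f_\gamma(\xi)$ efficiently from $P$ alone, by running $\Psi$. Lemma~\ref{lem:local} therefore gives:
\begin{equation}\label{eq:access}
\text{$\hat f_\gamma$ can be evaluated efficiently from $P$ and $Y_1[f_\gamma],\dots,Y_g[f_\gamma]$.}
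\end{equation}
Next, define a polynomial in $D$ variables by
\[
F_\gamma\define
\begin{cases}
Q_j&\text{if $\gamma$ is the $j$th input},\\
1&\text{if $\gamma$ is the constant},\\
\hat f_{\gamma'}+\hat f_{\gamma''}&\text{if $\gamma=\gamma'+\gamma''$},\\
\hat f_{\gamma'}\cdot\hat f_{\gamma''}&\text{if $\gamma=\gamma'\times\gamma''$}.
\end{cases}
\]
In every case $F_\gamma$ agrees with $f_\gamma$ on $H^D$ and has degree less than $2h$ in each variable. By~\eqref{eq:access}, it can be evaluated efficiently from $P$ and the compressions belonging to gates that precede $\gamma$.

\subsubsection{Computing the Compressions}

Fix a gate $\gamma$ and a block $j\in[g]$. Define
\[
Z_{\gamma,j,0}(y_{<j},v,y_{>j})\define\sum_{v'\in H^{\lambda-k}}\ \sum_{x_j\in H^\lambda}\chi_{v'}(v)\,B(v',x_j)\,F_\gamma(y_{<j},x_j,y_{>j}).
\]
This is a table in $D-k=d-1$ variables. On $H^{d-1}$ it agrees with the function~\eqref{eq:compression} for $f=f_\gamma$. One of its values is determined by $h^\lambda=\tau^{O(1)}$ values of $F_\gamma$.

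We now reduce its degree one variable at a time, as in~\cite{She92}. Rename the variables $t_1,\dots,t_{d-1}$. For $i=1,\dots,d-1$, put
\[
Z_{\gamma,j,i}(t_1,\dots,t_{d-1})\define\sum_{\alpha\in H}\chi_\alpha(t_i)\,Z_{\gamma,j,i-1}(t_1,\dots,t_{i-1},\alpha,t_{i+1},\dots,t_{d-1}).
\]
This step preserves the values on $H^{d-1}$. It makes the degree in $t_i$ less than $h$ and does not increase any other degree. So every $Z_{\gamma,j,i}$ is a table, and uniqueness of the extension gives
\begin{equation}\label{eq:last}
Z_{\gamma,j,d-1}=Y_j[f_\gamma].
\end{equation}

\begin{proof}[Proof of the Checking Lemma]
The successors of $P$ are the tables $Z_{\gamma,j,i}$, ordered lexicographically by $(\gamma,j,i)$. Each has $d-1$ variables. Their number is $gd$ times the number of gates of $\Psi$, which is $2^{O(n^{2/7})}$. If $d=1$, then $D=k<\lambda$, so $g=0$ and there are no successors.

For $i\ge1$, a value of $Z_{\gamma,j,i}$ is computed from $h$ values of the preceding successor. A value of $Z_{\gamma,j,0}$ is computed from $h^\lambda$ values of $F_\gamma$. Each of those is computed efficiently from $P$ and the compressions of earlier gates, which are earlier successors by~\eqref{eq:last}. This proves item 1.

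Let $\Phi_P\define\hat f_{\mathrm{out}}$, where $\mathrm{out}$ is the output gate of $\Psi$. Its total degree is at most $Dh\le nh\le q/2$. Item 2 follows from~\eqref{eq:access} and~\eqref{eq:last}. Finally, $\Phi_P$ is nonzero exactly when $f_{\mathrm{out}}(\xi)\ne0$ for some $\xi\in H^D$. By~\eqref{eq:index}, this happens exactly when $\gen(P)$ contains a solution, which is item 3.
\end{proof}

\appendix
\section{Appendix: Lower Densities and Applications}\label{sec:appendix}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $n$ is large. Put $L\define\lceil n^{1/4}\rceil+1$. Define a circuit $T'$ whose input is a vector $u\in\F_2^n$ and an $n\times L$ Toeplitz matrix $V$ over $\F_2$. It accepts if $T(u+Vi)=1$ for some $i\in\F_2^L$. This circuit has $n'=2n+L-1$ input bits and size $2^{O(n^{1/4})}\le2^{(n')^{2/7}}$.

For uniform $(u,V)$, the strings $u+Vi$ are uniform and pairwise independent. The number of solutions among them has mean at least $2$, and its variance is at most its mean. By Chebyshev's inequality, $T'$ accepts at least half of its inputs. Apply Theorem~\ref{thm:detailed} to $T'$ to get a canonical pair $(u,V)$, and output $u+Vi$ for the first $i$ that gives a solution.
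\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:primes}]
By~\cite{AKS04}, we can deterministically construct a circuit of size $\mathrm{poly}(n)$ that accepts exactly the $n$-bit primes. By the prime number theorem, it accepts an $\Omega(1/n)$ fraction of $\zo^n$. Apply Theorem~\ref{thm:main} for large $n$, and use brute force for the finitely many remaining lengths.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:search}]
Given an instance, deterministically construct the circuit that takes $m$ random bits as input, runs the randomized algorithm, and verifies its answer. Its size and the reciprocal of its acceptance probability are both at most $\mathrm{poly}(N)\le2^{m^{1/4}}$ for large $N$. Theorem~\ref{thm:main} finds a canonical random string on which the algorithm succeeds. Run the algorithm on that string.
\end{proof}

\begin{thebibliography}{GHRSSY26}
\small
\bibitem[AKS04]{AKS04} M.~Agrawal, N.~Kayal, and N.~Saxena. PRIMES is in P. \emph{Annals of Mathematics}, 160(2), 2004.
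\bibitem[Alm21]{Alm21} J.~Alman. Kronecker products, low-depth circuits, and matrix rigidity. In \emph{STOC}, 2021.
\bibitem[AW17]{AW17} J.~Alman and R.~Williams. Probabilistic rank and matrix rigidity. In \emph{STOC}, 2017.
\bibitem[CHR24]{CHR24} L.~Chen, S.~Hirahara, and H.~Ren. Symmetric exponential time requires near-maximum circuit size. In \emph{STOC}, 2024. arXiv:2309.12912.
\bibitem[CLORS23]{CLORS23} L.~Chen, Z.~Lu, I.~C. Oliveira, H.~Ren, and R.~Santhanam. Polynomial-time pseudodeterministic construction of primes. In \emph{FOCS}, 2023. arXiv:2305.15140.
\bibitem[CLP17]{CLP17} E.~Croot, V.~F. Lev, and P.~P. Pach. Progression-free sets in $\mathbb Z_4^n$ are exponentially small. \emph{Annals of Mathematics}, 185(1), 2017.
\bibitem[CT21]{CT21} L.~Chen and R.~Tell. Hardness vs randomness, revised: Uniform, non-black-box, and instance-wise. In \emph{FOCS}, 2021.
\bibitem[DE19]{DE19} Z.~Dvir and B.~Edelman. Matrix rigidity and the Croot--Lev--Pach lemma. \emph{Theory of Computing}, 15, 2019. arXiv:1708.01646.
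\bibitem[DGW19]{DGW19} Z.~Dvir, A.~Golovnev, and O.~Weinstein. Static data structure lower bounds imply rigidity. In \emph{STOC}, 2019.
\bibitem[GG11]{GG11} E.~Gat and S.~Goldwasser. Probabilistic search algorithms with unique answers and their cryptographic applications. ECCC TR11-136, 2011.
\bibitem[GHRSSY26]{GHRSSY26} M.~G\"o\"os, N.~Harms, A.~Riazanov, A.~Sofronova, D.~Sokolov, and W.~Yuan. Pseudodeterministic communication complexity. In \emph{STOC}, 2026.
\bibitem[GIPS21]{GIPS21} S.~Goldwasser, R.~Impagliazzo, T.~Pitassi, and R.~Santhanam. On the pseudo-deterministic query complexity of NP search problems. In \emph{CCC}, 2021.
\bibitem[GKR15]{GKR15} S.~Goldwasser, Y.~T. Kalai, and G.~N. Rothblum. Delegating computation: Interactive proofs for muggles. \emph{Journal of the ACM}, 62(4), 2015.
\bibitem[GS99]{GS99} V.~Guruswami and M.~Sudan. Improved decoding of Reed--Solomon and algebraic-geometry codes. \emph{IEEE Transactions on Information Theory}, 45(6), 1999.
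\bibitem[IW01]{IW01} R.~Impagliazzo and A.~Wigderson. Randomness vs time: Derandomization under a uniform assumption. \emph{Journal of Computer and System Sciences}, 63(4), 2001.
\bibitem[Li24]{Li24} Z.~Li. Symmetric exponential time requires near-maximum circuit size: Simplified, truly uniform. In \emph{STOC}, 2024.
\bibitem[LO87]{LO87} J.~C. Lagarias and A.~M. Odlyzko. Computing $\pi(x)$: An analytic method. \emph{Journal of Algorithms}, 8(2), 1987.
\bibitem[LOS21]{LOS21} Z.~Lu, I.~C. Oliveira, and R.~Santhanam. Pseudodeterministic algorithms and the structure of probabilistic time. In \emph{STOC}, 2021. arXiv:2103.08539.
\bibitem[MV05]{MV05} P.~B. Miltersen and N.~V. Vinodchandran. Derandomizing Arthur--Merlin games using hitting sets. \emph{Computational Complexity}, 14(3), 2005.
\bibitem[NW94]{NW94} N.~Nisan and A.~Wigderson. Hardness vs randomness. \emph{Journal of Computer and System Sciences}, 49(2), 1994.
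\bibitem[OS17]{OS17} I.~C. Oliveira and R.~Santhanam. Pseudodeterministic constructions in subexponential time. In \emph{STOC}, 2017. arXiv:1612.01817.
\bibitem[She92]{She92} A.~Shen. IP = PSPACE: Simplified proof. \emph{Journal of the ACM}, 39(4), 1992.
\bibitem[STV01]{STV01} M.~Sudan, L.~Trevisan, and S.~Vadhan. Pseudorandom generators without the XOR lemma. \emph{Journal of Computer and System Sciences}, 62(2), 2001.
\bibitem[TCH12]{TCH12} T.~Tao, E.~Croot, and H.~Helfgott. Deterministic methods to find primes. \emph{Mathematics of Computation}, 81(278), 2012.
\bibitem[TV07]{TV07} L.~Trevisan and S.~Vadhan. Pseudorandomness and average-case complexity via uniform reductions. \emph{Computational Complexity}, 16(4), 2007.
\bibitem[Wat26]{Wat26} T.~Watson. Pseudodeterminism and $\mathsf{MA}\neq\mathsf{NP}^{\mathsf{BPP}}$ in communication complexity. arXiv:2608.26425, 2026.
\end{thebibliography}

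\end{document}
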